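\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\title{The asymptotic theta number of random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{Definition}[section]
\newtheorem{definition}[defi]{Definition}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{L^{\downarrow}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\iso}{\operatorname{iso}}

\begin{document}

\begin{abstract}
We determine the asymptotic value of the theta number of Bachoc, Gundert and Passuello on the Linial--Meshulam complex $X^k(n,p)$. In every dimension $k$, and whenever $np(1-p)/\log n\to\infty$, it equals $(\nu_k(p)+o(1))\sqrt{n(1-p)/p}$ with high probability, where $\nu_k(p)$ is given by an explicit optimization problem for the semicircle law. For $k\geq2$ the value was known only up to a constant factor. For $k=1$ we obtain the Lov\'asz number of $G(n,p)$ for every edge density, which extends the recent theorem of Potechin and Xu for $p=1/2$.
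\end{abstract}

\maketitle

\section{Introduction}

The theta number $\vartheta(G)$ of Lov\'asz \cite{Lov} is a semidefinite upper bound for the independence number of a graph $G$. Its value on the random graph $G(n,p)$ measures how much this bound loses on a typical instance. Throughout, we write $q=1-p$. Juh\'asz \cite{Ju} proved that $\vartheta(G(n,p))$ has order $\sqrt{nq/p}$ for constant $p$, and Coja-Oghlan \cite{CO} extended this to sparse graphs and their complements.

Bachoc, Gundert and Passuello \cite{BGP} defined a theta number $\vartheta_k(X)$ for simplicial complexes of dimension $k$, with $\vartheta_1=\vartheta$. They studied it on the random complex $X^k(n,p)$ of \cite{LiMe,MW}, in which each $(k+1)$-subset of $[n]$ is a face independently with probability $p$. By \cite[Theorem 9.3]{BGP}, for every $c>0$ there are $c_0,c_1,c_2>0$ such that
\begin{equation}\label{eq:BGP}
c_1\sqrt{nq/p}\leq\vartheta_k(X^k(n,p))\leq c_2\sqrt{nq/p}
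\end{equation}
with probability at least $1-n^{-c}$, provided that $p,q\geq c_0\log(n)/n$. The sharp eigenvalue estimates of \cite{KR,LR} give $c_1\approx\sqrt k/2$ and $c_2\approx2\sqrt k$, which still leaves a factor of $4$.

Even for graphs, the leading constant has been hard to find. For graphs of large bounded degree it was identified in \cite{BKM,BT}. In the dense case, after the work of Feige and Grinberg \cite{FG}, Potechin and Xu \cite{PX} recently proved the conjectured formula $\vartheta(G(n,1/2))=(1+o(1))\sqrt n$. We know of no such result for another constant $p$, or for any $k\geq2$.

Our aim is to find the constant for all $k$ and $p$. Let $\tau$ denote integration against the semicircle law on $[-2,2]$, let $f_0,f_1,\dots$ be the coefficients of a function $f$ in the orthonormal polynomials of $\tau$, and define $\nu_k(p)>0$ by
\[
\frac1{\nu_k(p)^2}=\sup\bigg\{f_1^2-\frac{q}{\binom{k+1}2-q}\sum_{j\geq2}f_j^2\ :\ f\geq0,\ \tau(f)=1,\ \tau\big(\sqrt f\,\big)^2\geq1-\frac1k\bigg\}.
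\]
We prove in Theorem \ref{th:main} that, for every $\eps>0$ and a suitable $c_0$, the estimate \eqref{eq:BGP} holds with
\[
c_1=\nu_k(p)-\eps,\qquad c_2=\nu_k(p)+\eps.
\]
The optimizer $f$ is described in Section \ref{sec:constant}. For graphs and fixed $0<p<1$ the result reads
\begin{equation}\label{eq:graphs}
\vartheta(G(n,p))=(1+o(1))\sqrt{n\,\frac{\tau((s-x)_+)}{\tau((x-s)_+)}},\qquad\text{where }\ \tau\big(x(x-s)_+\big)=p.
\end{equation}
The case $p=1/2$, $s=0$ is the theorem of \cite{PX}. Our proof does not use that theorem. It does not cover the window in which $npq\to\infty$ but $npq=O(\log n)$.

Several ideas come from earlier work. From Potechin and Xu we take the plan of writing a certificate as a function of a matrix which solves a fixed point equation among graph matrices, together with the insight that the indecomposable graph matrices behave like free Wigner matrices. The role of vertex separators is from \cite{AMP}. Bounding random matrices by creation and annihilation operators is the method of \cite{BaKoMi,BKNPW}, and limiting algebras of creation operators appear in \cite{Sh}. Localization at links goes back to Garland \cite{Ga} and is used in \cite{GW,BGP}.

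Three further difficulties arise when $k\geq2$. Each variable of the program occurs in $\binom{k+1}2$ links at once. The links fail to be free along the coboundaries, which could create negative eigenvalues; we exclude these by a convexity property of the optimizer. Finally, there is no duality between a complex and its complement, so both a primal and a dual solution have to be constructed.

Section \ref{sec:complex} recalls the theta number, and Section \ref{sec:constant} studies $\nu_k(p)$. Section \ref{sec:diagrams} introduces the hypergraphs from which our solutions are built, and Section \ref{sec:operators} the corresponding operators. Section \ref{sec:links} explains how the links fit together. The main theorem is stated and proved in Section \ref{sec:random}.

\section{The theta number of a simplicial complex}\label{sec:complex}

We fix $k\geq1$ and put
\[
m=\binom{k+1}2,\qquad \kappa=1-\frac1k.
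\]
All tuples have distinct entries in $[n]$. If $F=(f_1,\dots,f_k)$, then $F_{-i}$ is obtained by deleting $f_i$, and $F^{i\to b}$ by replacing it with $b$. An \emph{array} is a real function $u(K,a,b)$ on $(k+1)$-tuples, where $K$ stands for the first $k-1$ entries. We define operators on functions of $k$-tuples by
\[
(M^i_u\psi)(F)=\sum_{b\notin F}u(F_{-i},f_i,b)\,\psi(F^{i\to b}),\qquad
(\Pi_i\psi)(F)=\frac1{n-k+1}\sum_{b\notin F_{-i}}\psi(F^{i\to b}).
\]
The $\Pi_i$ are orthogonal projections. Let $P_i=I-\Pi_i$ and $Q=P_1\cdots P_k$. An omitted index means $i=k$. Thus $M_u$ is the direct sum of the \emph{link matrices} $u_K=(u(K,a,b))_{a,b\notin K}$, which have zero diagonal.

We identify $(k-1)$-cochains with antisymmetric functions of $k$-tuples. If $y$ is a totally symmetric array, then $\sum_iM_y^i$ acts on cochains as the signed adjacency matrix $A_y$ in which the $(k+1)$-set $H$ has weight $y(H)$. The down-Laplacian of the complete complex is
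\[
\Ld=kI+A_1=(n-k+1)\sum_i\Pi_i.
\]
Its eigenvalues are $0$ and $n$, its trace is $k\binom nk$, and $Q$ fixes its kernel pointwise.

\begin{definition}[{\cite[Definition 5.1]{BGP}}]
Let $X$ be a complex on $[n]$, with set of $k$-faces $X_k$. Then $\vartheta_k(X)$ is the maximum of $\la\Ld,Y\ra$ over all matrices $Y\succeq0$ of trace $1$, indexed by $\binom{[n]}k$, which are the sum of a diagonal matrix and a matrix $A_y$ with $y=0$ on $X_k$.
\end{definition}

A matrix $Z$ indexed by $\binom{[n]}k$ extends to pairs of tuples by antisymmetry, and has link matrices $Z_K(a,b)=Z((K,a),(K,b))$. They are positive semidefinite if $Z$ is. Let $J$ be the all-ones matrix. For a feasible $Y$, summing over unordered $K$, we have
\begin{gather}
\sum_K\trace Y_K=k,\qquad \sum_K\la J,Y_K\ra=\la\Ld,Y\ra=k+2m\sum_Hy(H),\label{eq:local1}\\
\la Z,Y\ra=\sum_K\la Z_K,Y_K\ra-(k-1)\sum_FZ_{F,F}Y_{F,F}.\label{eq:local2}
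\end{gather}

\section{The constant $\nu_k(p)$}\label{sec:constant}

Let $\tau(f)=\frac1{2\pi}\int_{-2}^2f(x)\sqrt{4-x^2}\,dx$. The orthonormal polynomials satisfy $U_0=1$, $U_1=x$ and $xU_j=U_{j+1}+U_{j-1}$, and we write $f_j=\tau(fU_j)$. For $|t|<1$, the function $w_{[t]}=(1+t^2-tx)^{-1}$ satisfies
\begin{equation}\label{eq:poisson}
w_{[t]}=\sum_jt^jU_j,\qquad(1-t^2)\,w_{[t]}^2=\sum_j(j+1)t^jU_j.
\end{equation}
For $\delta\in[0,\infty]$ and $f_0>0$, with the convention $\infty\cdot0=0$, let
\[
\Gamma_\delta(f)=f_0^{-2}\Big(f_1^2-\delta\sum_{j\geq2}f_j^2\Big).
\]
The set $\cK=\{f\in L^2(\tau):f\geq0,\ \tau(\sqrt f)^2\geq\kappa\tau(f)\}$ is a closed convex cone, because $\tau(\sqrt f)^2$ is concave, homogeneous and continuous. For $p\in[0,1]$ we have by definition
\[
\nu_k(p)^{-2}=\sup_{0\neq f\in\cK}\Gamma_{1/\gamma}(f),\qquad\text{where }\gamma=\frac{m-q}q\in[0,\infty].
\]
The supremum is positive and at most $4$.

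\begin{definition}
A Lipschitz function $f$ is \emph{$\delta$-stable} if $\delta\sum_{j\geq2}jf_j^2<f_1^2$.

For $k\geq2$, a \emph{profile} is a smooth function $w>0$ on $[-2,2]$ such that $1/w$ is convex, $\tau(w)=1$ and $\tau(w^2)=1/\kappa$. A pair $(g,f)$ is \emph{admissible} if $g$ and $f$ are positive multiples of $1/w-\kappa$ and $w^2$ for a profile $w$. For $k=1$, it is admissible if $g$ and $f$ are nonzero, nonnegative and Lipschitz.
\end{definition}

For a Lipschitz function $f$, let $\Delta_f(x,x')=(f(x)-f(x'))/(x-x')$. Then
\begin{equation}\label{eq:quotient}
(\tau\otimes\tau)(\Delta_f)=f_1,\qquad(\tau\otimes\tau)(\Delta_f^2)=\sum_jjf_j^2.
\end{equation}
For polynomials this follows from $\Delta_{U_j}=\sum_{i<j}U_i(x)U_{j-1-i}(x')$. In general, we approximate $f$ uniformly by polynomials whose derivatives converge to $f'$ boundedly almost everywhere. This also shows that a $\delta$-stable function is a uniform limit of $\delta$-stable polynomials with converging values of $\Gamma_\delta$. (An $\infty$-stable function is already affine.)

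\begin{proposition}\label{prop:constant}
For every $p\in[0,1]$ and $\eps>0$, there is an admissible pair $(g,f)$ such that $g$ is $\gamma$-stable, $f$ is $1/\gamma$-stable, and
\[
\Gamma_\gamma(g)\geq\nu_k(p)^2-\eps,\qquad\Gamma_{1/\gamma}(f)\geq\nu_k(p)^{-2}-\eps.
\]
The function $\nu_k$ is continuous and nonincreasing on $[0,1]$, and $\nu_k(1)=\sqrt k/2$.
\end{proposition}

\begin{proof}
Let $(g,f)$ be admissible and let $\tilde f\in\cK$. Then $\tau(g\tilde f)\geq0$. This is clear for $k=1$, and for $k\geq2$ it follows from $\tau(\tilde f/w)\geq\tau(\tilde f^{1/2})^2\geq\kappa\tau(\tilde f)$. Since $\cK$ is invariant under $x\mapsto-x$, we get
\[
g_0\tilde f_0\geq|g_1\tilde f_1|-\Big(\sum_{j\geq2}g_j^2\Big)^{1/2}\Big(\sum_{j\geq2}\tilde f_j^2\Big)^{1/2}.
\]
The inequality $(a^2-b^2)(a'^2-b'^2)\leq(aa'-bb')^2$ now gives $\Gamma_\gamma(g)\Gamma_{1/\gamma}(\tilde f)\leq1$ when both factors are positive. So a stable admissible pair satisfies
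\[
\Gamma_\gamma(g)\leq\nu_k(p)^2\leq1/\Gamma_{1/\gamma}(f),
\]
and it suffices to find one for which $\Gamma_\gamma(g)\Gamma_{1/\gamma}(f)$ is arbitrarily close to $1$.

Suppose first that $0<\gamma<\infty$, and put $\theta=q/m$, so that $\gamma=(1-\theta)/\theta$. Let $f$ be the projection of $s-x$ onto $\cK$. It depends continuously on $s$, vanishes for $s\leq-2$, and equals $s-x$ for large $s$. We can therefore choose $s$ with $f_1=-\theta$. Put $g=f+x-s$. If $k=1$, then $f=(s-x)_+$ and $g=(x-s)_+$.

If $k\geq2$, the function $1$ is a Slater point. So, for some multiplier $\mu\geq0$, the function $f$ minimizes
\[
\tfrac12\tau\big((f+x-s)^2\big)+\mu\big(\kappa\tau(f)-\tau(\sqrt f)^2\big)
\]
among nonnegative functions. If $\mu=0$, then $f=(s-x)_+$, and $s<0$ because $\theta<1/2$. The Cauchy--Schwarz inequality would give $\tau(\sqrt f)^2<\tau(f)/2$, which contradicts $f\in\cK$. Hence $\mu>0$, and the constraint is an equality.

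Put $r=\tau(\sqrt f)>0$. Replacing $\tau(\sqrt f)^2$ by $2r\tau(\sqrt f)$ in the functional preserves its convexity and its directional derivatives at $f$. We may thus minimize pointwise. With $w=\sqrt f/r$, this gives $w>0$ and
\begin{equation}\label{eq:cubic}
g=\mu(1/w-\kappa),\qquad x-s=\mu(1/w-\kappa)-r^2w^2.
\end{equation}
The last expression is an increasing concave function of $1/w$. So $1/w$ is a smooth increasing convex function of $x$, and $w$ is a profile.

For every $k$, we now have $\tau(fg)=0$, $g_1=1-\theta$, and $g_j=f_j$ for $j\geq2$. Moreover $0\leq\Delta_g\leq1$, with strict inequalities on a set of positive measure. By \eqref{eq:quotient},
\[
\sum_{j\geq2}jg_j^2<g_1-g_1^2=\theta(1-\theta),
\]
which says both that $g$ is $\gamma$-stable and that $f$ is $1/\gamma$-stable. The relation $\tau(fg)=0$ reads $f_0g_0=\theta(1-\theta)-\sum_{j\geq2}g_j^2$. Hence
\begin{equation}\label{eq:value}
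\Gamma_\gamma(g)=\gamma f_0/g_0=1/\Gamma_{1/\gamma}(f)=\nu_k(p)^2.
\end{equation}

Next let $\gamma=\infty$, that is, $p=1$. For $k\geq2$, the function $w_{[t]}$ with $t=k^{-1/2}$ is a profile. By \eqref{eq:poisson}, the corresponding pair has $\Gamma_\infty(g)=k/4$ and $\Gamma_0(f)=4/k$. For $k=1$, take $g=2-x$ and $f=w_{[t]}^2$ with $t$ close to $1$. The case $\gamma=0$ occurs only for $k=1$ and $p=0$, and there we exchange these two functions.

Finally, $\nu_k^{-2}$ is a finite supremum of nonincreasing affine functions of $1/\gamma\in[0,\infty)$, so it is nonincreasing and continuous in this variable. Continuity at the remaining point $k=1$, $p=0$ follows from $\nu_1(p)\nu_1(1-p)=1$, which is seen by replacing $s$ with $-s$.
\end{proof}

\begin{remark}
For $k\geq2$, the optimizer is thus a multiple of the square of the positive root of the cubic equation \eqref{eq:cubic}. Testing with $w_{[t]}^2$ for $t=k^{-1/2}$ shows that $\nu_k(p)=(1+O(k^{-3}))\sqrt k/2$ as $k\to\infty$, uniformly in $p$.
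\end{remark}

The convexity of $1/w$ will be used through the following inequality.

\begin{lemma}\label{lem:variance}
If $w$ is a profile and $t=\tau(xw)$, then $\tau((x-t)^2w)\leq1$.
\end{lemma}

\begin{proof}
We have $t^2\leq\tau(w^2)-1=1/(k-1)\leq1$. The case $t^2=1$ would force $w=1\pm x$, which is not positive, so $|t|<1$. By \eqref{eq:poisson}, $w-w_{[t]}$ is orthogonal to $1$ and $x$, and $\tau((x-t)^2w_{[t]})=1$. Since $1/w$ is convex and $1/w_{[t]}$ is affine, the set $\{w>w_{[t]}\}$ is an interval. If it is empty, then $w=w_{[t]}$. Otherwise let $x_1,x_2$ be its endpoints. Then
\[
\tau\big((w-w_{[t]})(x-t)^2\big)=\tau\big((w-w_{[t]})(x-x_1)(x-x_2)\big)\leq0.\qedhere
\]
\end{proof}

\section{Diagrams}\label{sec:diagrams}

From now on we fix a sequence of pairs $(n,p)$ such that
\begin{equation}\label{eq:sequence}
n\to\infty,\qquad d/\log n\to\infty\quad\text{for }d=npq,\qquad p\to p_*\in[0,1].
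\end{equation}
We put $q_*=1-p_*$ and $\gamma_*=(m-q_*)/q_*$. For a $(k+1)$-set $H$, let $\eta_H=q$ if $H$ is a face of $X^k(n,p)$, and $\eta_H=-p$ otherwise.

\begin{definition}
A \emph{diagram} is a $(k+1)$-uniform hypergraph with an ordered list $(K,a,b)$ of $k+1$ distinct \emph{roots}, built by the following rules.
\begin{enumerate}
\item The single edge $e$ formed by the roots is a diagram.
\item Permuting the roots of a diagram $\alpha$ by $\pi$ gives a diagram $\pi\alpha$.
\item If $\alpha$ and $\beta$ are diagrams with roots $(K,a,v)$ and $(K,v,b)$ and no other common vertex, their union with roots $(K,a,b)$ is a diagram $\alpha\otimes\beta$. We call $v$ the \emph{junction}.
\item Adding to $\pi(\alpha\otimes\beta)$ the edge formed by its roots gives a diagram $\eta\pi(\alpha\otimes\beta)$.
\end{enumerate}
\end{definition}

The vertices other than the roots are \emph{inner}. We fix one construction of each diagram, and call an edge \emph{basic} if it comes from rule (1). Let $\ell(\alpha)=|V(\alpha)|-k$, and let $\bar\alpha$ be obtained by exchanging $a$ and $b$. Two vertices are adjacent if some edge contains both. Connectivity, also after the deletion of vertices, refers to this graph.

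\begin{lemma}\label{lem:count}
Let $\alpha$ be a diagram.
\begin{enumerate}
\item There are $\ell(\alpha)$ basic edges. A set $B$ of at least $k$ vertices contains at most $|B|-k$ of them, and at most $|B|-k-1$ if $B\neq V(\alpha)$ and $B$ contains all roots.
\item A nonempty set $C$ of vertices with at most one root meets at least $|C|$ basic edges. If it has no root, it meets at least $|C|+1$.
\item After deleting at most $k$ vertices, every component contains a root. After deleting at most $k-1$ vertices, every component contains at least two roots. In particular, deleting $k-1$ roots leaves $\alpha$ connected.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction, and only products need attention. Let $B_1,B_2$ be the traces of $B$ on the two factors. If one of them has fewer than $k$ elements, it contains no edge and the bound follows from the other. Otherwise $B$ contains at most
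\[
|B_1|+|B_2|-2k=|B|-k-|(K\cup\{v\})\setminus B|
\]
basic edges. If $B$ is a proper subset containing the roots, we gain one more: from this formula if $v\notin B$, and from the induction hypothesis if $v\in B$.

For (2), apply (1) to the complement of $C$. The edges meeting $C$ lie in the union of $C$ and its neighbours. So, by (1) and (2), $C$ has at least $k$ neighbours outside $C$, and at least $k+1$ if it has no root. This gives (3).
\end{proof}

A diagram is \emph{prime} if no inner vertex separates $a$ from $b$ in $\alpha-K$, and \emph{composite} otherwise. We say that $\pi$ \emph{moves $K$} if it does not preserve the set of the first $k-1$ roots.

\begin{lemma}\label{lem:prime}
If $\pi$ moves $K$, then $\pi(\alpha\otimes\beta)$ is prime. Every diagram is a product of primes in a unique way.
\end{lemma}

\begin{proof}
Let $(K',a',b')$ be the new list of roots. By symmetry we may assume that $a'\in K$ and $b'\in K\cup\{a\}$. Suppose that an inner vertex $x$ separates $a'$ from $b'$ after the deletion of $K'$. By Lemma \ref{lem:count}(3), there is a path from $a'$ to $b'$ whose other vertices are inner vertices of $\alpha$. So $x$ is an inner vertex of $\alpha$. If $b'\in K$, the same holds for $\beta$, a contradiction.

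Thus $b'=a$, and $K'\cup\{x\}$ contains only $k-1$ vertices of $\alpha$. After their deletion, $a$ is still joined in $\alpha$ to another root, which is $a'$ or the junction $v$. Since $v$ is joined to $a'$ through inner vertices of $\beta$, we again have a contradiction.

The diagrams given by rules (1) and (4) are prime, because their roots are adjacent. So a composite diagram is a product of two smaller ones. In a product of primes, the inner vertices which separate $a$ from $b$ are exactly the junctions. This gives uniqueness.
\end{proof}

A \emph{field} is a finite formal real linear combination of diagrams. It is prime, or composite, if all its diagrams are. It is \emph{symmetric} if it is invariant under all $\pi$ that do not move $K$. We extend the operations above linearly. Let $\iso(\alpha,\beta)$ be the number of hypergraph isomorphisms that respect the lists of roots. With $0^0=1$, the formula
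\[
\la\alpha,\beta\ra=(p_*q_*)^{|E(\alpha)|-\ell(\alpha)}\iso(\alpha,\beta)
\]
defines a positive semidefinite form on fields. By Lemma \ref{lem:prime}, it has the following properties.
\begin{itemize}
\item[(F1)] Products of different numbers of prime fields are orthogonal. For prime fields, $\la u_1\otimes\dots\otimes u_j,u'_1\otimes\dots\otimes u'_j\ra=\prod_i\la u_i,u'_i\ra$.
\item[(F2)] Let $\rho,\rho'$ be composite. If $\pi$ moves $K$, then $\pi\rho$ is prime, hence orthogonal to $\rho'$. For all $\pi,\pi'$, the fields $e$, $\pi\rho$ and $\eta\pi'\rho'$ are mutually orthogonal, and $\la\eta\pi\rho,\eta\pi'\rho'\ra=p_*q_*\la\pi\rho,\pi'\rho'\ra$.
\end{itemize}

A \emph{placement} of $\alpha$ is an injective map $\varphi:V(\alpha)\to[n]$. We also write $\alpha$ for the random array
\[
\alpha(K,a,b)=d^{-\ell(\alpha)/2}\sum_\varphi\prod_{H\in E(\alpha)}\eta_{\varphi(H)},
\]
where $\varphi$ runs over the placements which send the roots to the given tuple. For arrays, $\eta$ acts as multiplication by $\eta_{K\cup\{a,b\}}$.

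We need one correction. The \emph{broken product} $\alpha|\beta$ is defined like $\alpha\otimes\beta$, except that the two copies of the junction are not identified. Its array is the same sum over placements, normalized by $n^{-1}d^{-(\ell(\alpha)+\ell(\beta))/2}$. For a product $\alpha=\alpha_1\otimes\dots\otimes\alpha_j$ of primes, we define the array
\[
\alpha^\circ=\alpha-\sum_{i=1}^{j-1}(\alpha_1\otimes\dots\otimes\alpha_i)\,|\,(\alpha_{i+1}\otimes\dots\otimes\alpha_j).
\]
The map $u\mapsto u^\circ$ extends linearly, and commutes with every $\pi$ that does not move $K$.

\section{The operators of a diagram}\label{sec:operators}

\subsection{A limiting algebra}

For a set $O$ of $(k+1)$-subsets of $[n]$, let $\xi_O=\prod_{H\in O}(\eta_H/\sqrt{pq})$. These random variables form an orthonormal basis, and
\begin{equation}\label{eq:mult}
\eta_H\xi_O=\begin{cases}\sqrt{pq}\,\xi_{O\cup\{H\}}&\text{if }H\notin O,\\
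\sqrt{pq}\,\xi_{O\setminus\{H\}}+(q-p)\xi_O&\text{if }H\in O.\end{cases}
\end{equation}
In these three terms we say that $H$ is \emph{created}, \emph{annihilated} and \emph{kept}, respectively.

Random matrices indexed by $k$-tuples act by multiplication on the space of random vectors. This space has an orthonormal basis indexed by the \emph{states} $(O,F)$, where $F$ is a $k$-tuple. The \emph{support} of a state is $V(O)\cup F$, where $V(O)$ is the set of vertices covered by $O$.

Put $D=\min(\sqrt{d\log n},\log^2n)$, so that $\log n\ll D\ll d$. Let $E_s$ be the projection onto the states with $|O|\leq D+s$. Consider the sequences $T=(T_n)$ of operators which change $|O|$ by a bounded amount and for which
\[
\|T\|:=\sup_{s\geq0}\limsup_n\|T_nE_s\|<\infty.
\]
They form a $*$-algebra on which $\|\cdot\|$ is a $C^*$-seminorm. We denote its separated completion by $\cA$. Identities and inequalities between sequences of operators are understood in $\cA$. In particular, convergent scalar coefficients may be replaced by their limits.

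We say \emph{with high probability} for ``with probability $1-o(n^{-c})$ for every $c$''.

\begin{lemma}\label{lem:transfer}
Let $T\in\cA$ be a sequence of random matrices whose entries are polynomials of bounded degree in the $\eta_H$, and let $\eps>0$. With high probability, $T_n$ has norm at most $\|T\|+\eps$. If $T_n$ is symmetric and $T\geq0$ in $\cA$, then $T_n\succeq-\eps I$ with high probability.
\end{lemma}

\begin{proof}
Let $r$ be the integer part of a sufficiently small constant multiple of $D$. Starting from $(\emptyset,F)$, the first $r$ powers of $T_n^*T_n$ only reach states with $|O|\leq D$. So $\mathbb E\trace(T_n^*T_n)^r\leq n^k(\|T\|+\eps/2)^{2r}$ for large $n$. As $r\gg\log n$, Markov's inequality gives the first claim. For the second, apply the first to $\|T\|I-T$.
\end{proof}

The commutator of $\Pi_i$ and $\Pi_j$ has $O(n)$ nonzero entries in each row and column, each of size $O(n^{-2})$. So the $\Pi_i$ commute in $\cA$, and $Q$ is a projection in $\cA$.

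We will use the \emph{Schur test}: a matrix whose absolute row sums are at most $R$ and whose absolute column sums are at most $R'$ has norm at most $\sqrt{RR'}$. The notation $\tilde O$ hides powers of $\log n$. All supports that occur have size $\tilde O(1)$. We also use the following observation.
\begin{itemize}
\item[($*$)] Suppose that a connected set $C\subset V(\alpha)$ is placed so that the edges of $O$ meeting its image are exactly the images of the edges meeting $C$. Then $O$ and the image of one vertex of $C$ determine the placement of $C$ and its neighbours up to $O(1)$ choices.
\end{itemize}
Indeed, we can explore $C$ from that vertex, and we only meet vertices of bounded degree in $O$.

\subsection{Creation operators}

For a diagram $\alpha$ with $\ell=\ell(\alpha)$, let
\[
\Lambda^i_\alpha(O,F)=n^{-\ell/2}(pq)^{(|E(\alpha)|-\ell)/2}\sum_\varphi\big(O\cup\varphi(E(\alpha)),\,F^{i\to\varphi(a)}\big).
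\]
The sum is over the placements with $\varphi(K)=F_{-i}$ and $\varphi(b)=f_i$ which send the other $\ell$ vertices outside the support of $(O,F)$. These $\ell$ vertices form a connected set, by Lemma \ref{lem:count}(3). So a column involves at most $n^\ell$ placements and, by ($*$), a row involves $O(1)$. Hence $\Lambda_\alpha^i\in\cA$. We have
\begin{equation}\label{eq:creation}
\Lambda^i_{\alpha\otimes\beta}=\Lambda^i_\alpha\Lambda^i_\beta,\qquad Q\Lambda^i_\alpha=\Lambda^i_\alpha.
\end{equation}
The first identity is immediate. For the second, note that every state $(O,F)$ produced by $\Lambda_\alpha^i$ has $F\subset V(O)$. On the span of such states, each $\Pi_l$ has norm $\tilde O(n^{-1/2})$.

\begin{proposition}\label{prop:normal}
The following hold in every coordinate, whose index we omit.
\begin{enumerate}
\item If $\alpha_1,\dots,\alpha_j$ are prime, then
\[
M_{\alpha_1\otimes\dots\otimes\alpha_j}=\sum_{i=0}^j\Lambda_{\alpha_1}\cdots\Lambda_{\alpha_i}\Lambda^*_{\bar\alpha_{i+1}}\cdots\Lambda^*_{\bar\alpha_j}.
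\]
\item $M_{\alpha|\beta}=\Lambda_\alpha\Pi\Lambda^*_{\bar\beta}$.
\item $M_{\pi(\alpha|\beta)}=0$ if $\pi$ moves $K$, and $M_{\eta\pi(\alpha|\beta)}=0$ for every $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\alpha=\alpha_1\otimes\dots\otimes\alpha_j$, $V=V(\alpha)$ and $\ell=\ell(\alpha)$. By \eqref{eq:mult}, $M_\alpha$ is a sum of transitions from an input state to an output state. A transition is given by a placement of $\alpha$ in which each edge is created, annihilated or kept.

Every vertex of $\alpha$ is placed in the support of the input or of the output. Let $C^-$, $C^+$ and $S$ be the sets of vertices placed in the input support only, in the output support only, and in both. Then $K\subset S$, $a\notin C^-$ and $b\notin C^+$. Kept edges lie in $S$, and no edge meets both $C^-$ and $C^+$. The \emph{pattern} of the transition consists of these three sets and the status of each edge. There are $O(1)$ patterns, and we treat them separately.

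Suppose that $h$ basic edges are kept, and that $h'$ nonbasic edges are not kept. The weight of a transition is at most $n^{-\ell/2}(pq)^{(h'-h)/2}$ in absolute value. There are $\tilde O(n^{|C^+|})$ transitions with a given input and $\tilde O(n^{|C^-|})$ with a given output. By the Schur test, the pattern has norm
\begin{equation}\label{eq:crude}
\tilde O\big(n^{(k+h-|S|)/2}\,d^{-h/2}\,(pq)^{h'/2}\big).
\end{equation}

Each component of $\alpha-S$ lies in $C^-$ or in $C^+$, so it contains at most one root. Let $r$ be the number of components without a root, and let $\ell_S\geq h$ be the number of basic edges inside $S$. Lemma \ref{lem:count}(2) gives $\ell\geq\ell_S+|V|-|S|+r$, that is,
\[
|S|\geq k+\ell_S+r.
\]
So \eqref{eq:crude} tends to $0$ unless $|S|=k+h$, $\ell_S=h$ and $r=0$, which we now assume. Then $C^-$ is empty or is a connected set containing $b$. The same holds for $C^+$ and $a$.

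\emph{The case $h\geq1$.} If $h'\geq1$, then \eqref{eq:crude} is $\tilde O(n^{-1/2})$, so let $h'=0$. Let $S^-$ be the set of vertices of $S$ which belong to $K\cup\{b\}$ or are adjacent to $C^-$. Define $S^+$ likewise, with $a$ and $C^+$. Let $O_0$ be the set of edges common to the input and the output.

Every annihilated edge is basic, so it is not inside $S$, and it therefore lies in $C^-\cup S^-$. Hence the input is determined by $O_0$ and the placement of $C^-\cup S^-$. Conversely, by ($*$), the input determines these data up to $O(1)$ choices.

For a vector $\psi$, let $\psi^-(O_0,\varphi|_{S^-})$ be the sum of $|\psi(\text{input})|$ over the possible placements of $C^-$. By Cauchy--Schwarz, $\|\psi^-\|=O(n^{|C^-|/2})\|\psi\|$. Define $\psi^+$ in the same way from a vector $\psi'$, using outputs. The bilinear form of the pattern at $(\psi',\psi)$ is at most
\[
n^{-\ell/2}(pq)^{-h/2}\sum_{O_0}\ \sum_{\varphi:S\to[n]}\psi^-(O_0,\varphi|_{S^-})\,\psi^+(O_0,\varphi|_{S^+})\prod_{H\text{ kept, basic}}1_{\varphi(H)\in O_0}.
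\]

We claim that every vertex of $S$ occurs in at least two of these $h+2$ factors. By Lemma \ref{lem:count}(1), the kept basic edges cover $S$. A root in $S$ also lies in $S^-$ or $S^+$. An inner vertex lies in at least two basic edges, and each of them is kept or meets $C^-\cup C^+$. This proves the claim.

A sum of this kind is at most the product of the $\ell^2$-norms of its factors: sum over one variable at a time and apply Cauchy--Schwarz (this is a case of Finner's inequality \cite{Fi}). Each indicator has norm $O(\sqrt D)$. A last application of Cauchy--Schwarz, over $O_0$, bounds the norm of the pattern by
\[
O\big(n^{(|V|-|S|-\ell)/2}(pq)^{-h/2}D^{h/2}\big)=O\big((D/d)^{h/2}\big)=o(1).
\]

\emph{The case $h=0$.} Now $S=K\cup\{v\}$ contains no edge, and $v$ is $a$, $b$ or a junction. Everything on the side of $b$ is annihilated, and everything on the side of $a$ is created. If $v$ has $i$ factors on the side of $a$, we obtain the $i$-th term of (1), except that this term also allows a vertex of $C^+$ and a vertex of $C^-$ to have the same image. For such transitions, both counts in the Schur test drop by a factor $n$, so they contribute $\tilde O(1/n)$. This proves (1).

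(2) and (3). A broken product has one more vertex than the product, and an additional factor $1/n$. So \eqref{eq:crude} becomes $\tilde O(n^{(k-1+h-|S|)/2}d^{-h/2})$. Any $h\geq1$ basic edges cover at least $k+h$ vertices, because this holds in $\alpha\otimes\beta$. A pattern is therefore negligible unless $h=0$ and $S$ consists of the first $k-1$ roots. The deletion of these roots must then separate the last two.

In (3) this does not happen. The last two roots are either adjacent, or both roots of $\alpha$, or both roots of $\beta$, and Lemma \ref{lem:count}(3) applies.

In (2), the only remaining pattern annihilates $\beta$ and creates $\alpha$. Its transitions occur in $\Lambda_\alpha\Pi\Lambda_{\bar\beta}^*$, with $1/(n-k+1)$ in place of $1/n$. In the other transitions of that operator, a copy of the junction is placed in $V(O_0)$, or the images of $\alpha-K$ and $\beta-K$ meet. For these, at least one count in the Schur test gains a factor $\tilde O(1/n)$, so they are negligible.
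\end{proof}

\begin{proposition}\label{prop:relations}
If $u$ and $u'$ are prime fields, then
\[
P_i(\Lambda^i_u)^*\Lambda^i_{u'}P_i=\la u,u'\ra P_i,\qquad Q(\Lambda^i_u)^*\Lambda^j_{u'}Q=0\quad\text{for }i\neq j.
\]
\end{proposition}

\begin{proof}
Let $\alpha,\beta$ be prime diagrams, and let $i,j$ be arbitrary. Up to the weights, the entry of $(\Lambda^i_\alpha)^*\Lambda^j_\beta$ in row $(O_1,F_1)$ and column $(O_2,F_2)$ counts the ways in which a state $(O,F)$ arises both by creating $\alpha$ from $(O_1,F_1)$ and by creating $\beta$ from $(O_2,F_2)$.

We identify $\alpha$ and $\beta$ with their images, and write $F_1=F^{i\to b_1}$ and $F_2=F^{j\to b_2}$. The set $A=V(\alpha)\setminus F_1$ is the component of $f_i$ in $O-F_1$, and the edges of $\alpha$ are the edges of $O$ that meet $A$. The same holds for $B=V(\beta)\setminus F_2$, with $f_j$, $F_2$ and $\beta$. We split the operator into $O(1)$ terms, according to which vertices of $\alpha$ and $\beta$ coincide.

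If $i=j$ and $b_1=b_2$, then the two images are equal. These terms contribute $\la\alpha,\beta\ra I$. Let $T$ be any other term. It suffices to show that $TP_i=0$ or $P_jT=0$.

If $b_2\notin V(\alpha)$, then $\alpha-F_2$ is obtained by deleting $k-1$ roots. It is thus connected, and it contains $f_j$ and $b_1$, so $b_1\in B$. Hence $b_1\in V(\beta)$ or $b_2\in V(\alpha)$. Passing to the adjoint if necessary, we may assume that $b_1\in V(\beta)$.

All roots of $\alpha$ outside $F_2$ now lie in $B$. By Lemma \ref{lem:count}(3), all of $\alpha-F_2$ lies in $B$. So every edge of $\alpha$ is an edge of $\beta$, and no vertex of $A$ is covered by $O_2$.

Let $x$ be the $i$-th entry of $F_2$. We claim that $x\in A$. If $i\neq j$, then $x=f_i$ and this is clear. If $i=j$, then $x=b_2$, and $b_1$ is an inner vertex of $\beta$. Since $\beta$ is prime, $f_i$ and $b_2$ are joined in $\beta-F_1$, so again $x\in A$.

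Thus $x\notin V(O_1)\cup F_1\cup V(O_2)$. Fix a row of $T$, and fix everything in the column index except $x$. By invariance under permutations of $[n]$, the entry of $T$ is then constant in $x$, apart from $\tilde O(1)$ values at which it vanishes. So the absolute row sums of $TP_i$ are at most $\tilde O(1/n)$ times the largest row sum of $T$. Its absolute column sums are at most twice the largest column sum of $T$.

By ($*$), the row sums of $T$ are $O(n^{(\ell(\alpha)-\ell(\beta))/2})$, and its column sums are $O(n^{(\ell(\beta)-\ell(\alpha))/2})$. The Schur test gives $TP_i=0$.
\end{proof}

For a prime field $u$, put $W_u=\Lambda_uP$ and $\Xi_u=W_u+W_{\bar u}^*$. We regard these as elements of the algebra $P\cA P$, whose unit is $P$. We have $W_u^*W_{u'}=\la u,u'\ra P$, hence $\|\Xi_u\|\leq2\|u\|$. Proposition \ref{prop:normal} and \eqref{eq:creation} show that, for prime fields $u_1,\dots,u_j$,
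\[
PM_{(u_1\otimes\dots\otimes u_j)^\circ}P=\sum_{i=0}^jW_{u_1}\cdots W_{u_i}W^*_{\bar u_{i+1}}\cdots W^*_{\bar u_j}.
\]
Now let $\sigma$ be a symmetric prime field of norm $1$. Then $W=W_\sigma$ is an isometry, and $\Xi=\Xi_\sigma=W+W^*$ is self-adjoint with spectrum in $[-2,2]$. By induction, $U_j(\Xi)=\sum_{i=0}^jW^i(W^*)^{j-i}$. Therefore, for prime fields $u$ and $\chi$ with $\la\chi,\sigma\ra=0$,
\begin{equation}\label{eq:wick}
PM_uP=\Xi_u,\qquad PM_{(\sigma^{\otimes j})^\circ}P=U_j(\Xi),\qquad PM_{(\sigma^{\otimes j}\otimes\chi)^\circ}P=U_j(\Xi)\,\Xi_\chi.
\end{equation}
The same holds in coordinate $i$, where we write $W_i$ and $\Xi_i$ for $W$ and $\Xi$.

\section{From the links to the complex}\label{sec:links}

In this section, $k\geq2$, $w$ is a profile, and $\sigma$ is a symmetric prime field of norm $1$. The first proposition will give the positivity of our primal solution. For free variables, it would follow from the usual description of the edge of a free convolution (compare \cite{Le}). Here the orthogonality relation of Proposition \ref{prop:relations} holds only after compression by $Q$, and Lemma \ref{lem:variance} makes up for this.

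\begin{proposition}\label{prop:positive}
If $g=1/w-\kappa$, then $Q\big(\sum_{i=1}^kg(\Xi_i)\big)Q\geq0$.
\end{proposition}

\begin{proof}
Represent $\cA$ faithfully on a Hilbert space, and let $\psi=Q\psi$. For a fixed $i$, put
\[
\zeta_0=\psi-W_iW_i^*\psi,\qquad\zeta_1=(P_i-Q)W_i^*\psi.
\]
Since $W_i=QW_i$, both vectors lie in $\ker W_i^*$, and $\zeta_0=Q\zeta_0$ is orthogonal to $\zeta_1$. For $\zeta,\zeta'\in\ker W_i^*$ in the range of $P_i$, we have $U_j(\Xi_i)\zeta'=W_i^j\zeta'$. Hence $\la\zeta,h(\Xi_i)\zeta'\ra=\tau(h)\la\zeta,\zeta'\ra$ for every continuous $h$.

Take $t=\tau(xw)$ and $\zeta=\zeta_0+(\Xi_i-t)\zeta_1$. Then $\la\psi,\zeta\ra=\|\zeta_0\|^2+\|\zeta_1\|^2$. By Lemma \ref{lem:variance}, $\la\zeta,w(\Xi_i)\zeta\ra\leq\|\zeta_0\|^2+\|\zeta_1\|^2$. So
\[
\la\psi,w(\Xi_i)^{-1}\psi\ra\geq2\la\psi,\zeta\ra-\la\zeta,w(\Xi_i)\zeta\ra\geq\|\zeta_0\|^2+\|\zeta_1\|^2=\|\psi\|^2-\|QW_i^*\psi\|^2.
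\]
By Proposition \ref{prop:relations}, the $W_iQ$ are partial isometries with orthogonal ranges. Thus $\sum_i\|QW_i^*\psi\|^2\leq\|\psi\|^2$. Summing over $i$ gives the lower bound $(k-1)\|\psi\|^2=k\kappa\|\psi\|^2$, as required.
\end{proof}

The second proposition will give a positive semidefinite matrix with prescribed links. It uses sums over non-backtracking walks, as \cite{BT} does for graphs.

\begin{proposition}\label{prop:gram}
For every $\eps>0$, there are arrays $\phi_1,\dots,\phi_N$, antisymmetric in their first $k$ arguments and polynomial of bounded degree in the $\eta_H$, such that $M_{\phi_l}\in\cA$ and
\[
\Big\|\frac1N\sum_{l=1}^NPM_{\phi_l}PM_{\phi_l}^*P-w(\Xi)^2\Big\|\leq\eps.
\]
\end{proposition}

\begin{proof}
By uniform approximation, we may replace $w$ with a polynomial such that $w_0=1$ and $\sum_{j\geq1}w_j^2=1/(k-1)$. Let $\chi$ be a prime field, antisymmetric under permutations of $K$. Put
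\[
R\chi=\sum_{j\geq1}w_j\,\sigma^{\otimes j}\otimes\chi,\qquad G\chi=-\sum_{i=1}^{k-1}\pi_iR\chi,
\]
where $\pi_i$ exchanges the $i$-th root with $a$. Then $R\chi+G\chi$ is antisymmetric in its first $k$ roots. By (F2), $G\chi$ is again prime and antisymmetric in $K$. By (F1) and (F2),
\[
\la G\chi,G\chi'\ra=(k-1)\sum_{j\geq1}w_j^2\,\la\chi,\chi'\ra=\la\chi,\chi'\ra.
\]

We need one such field of positive norm. Consider the hypergraph on $x_1,\dots,x_{2k}$ whose edges are the $k$ intervals of length $k+1$, with roots $(x_1,\dots,x_k,x_{2k})$. Splitting off the first edge repeatedly shows that it is a diagram with only basic edges. It is a product over $\{x_2,\dots,x_k\}\neq K$, so it is prime by Lemma \ref{lem:prime}. For $i\leq k$, the root $x_i$ has degree $i$. Hence its antisymmetrization in $K$ has positive norm. Let $\chi_0$ be this field, normalized.

The map $G$ increases the number of vertices. So the fields $G^t\chi_0$ are orthonormal, and they are orthogonal to $\sigma$ for large $t$. Choose disjoint intervals $I_1,\dots,I_N$ of such $t$, each of length $N$, and put
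\[
\chi_l=N^{-1/2}\sum_{t\in I_l}G^t\chi_0,\qquad\phi_l=(R\chi_l)^\circ-\sum_{i=1}^{k-1}\pi_i(R\chi_l)^\circ.
\]
The arrays $\phi_l$ have the required antisymmetry. The $\chi_l$ are orthonormal, and $\|G\chi_l-\chi_l\|=\sqrt{2/N}$. By Proposition \ref{prop:normal}(3) and \eqref{eq:wick},
\[
PM_{\phi_l}P=(w(\Xi)-P)\,\Xi_{\chi_l}+\Xi_{G\chi_l}=w(\Xi)\,\Xi_{\chi_l}+O(N^{-1/2}).
\]
Finally,
\[
\Xi_{\chi_l}\Xi_{\chi_l}^*=P+W_{\chi_l}W_{\chi_l}^*+W_{\chi_l}W_{\bar\chi_l}+(W_{\chi_l}W_{\bar\chi_l})^*.
\]
The $W_{\chi_l}$ are isometries with orthogonal ranges, so $\|\sum_lW_{\chi_l}W_{\chi_l}^*\|\leq1$ and $\|\sum_lW_{\chi_l}W_{\bar\chi_l}\|\leq\sqrt N$. The average of the $\Xi_{\chi_l}\Xi_{\chi_l}^*$ is therefore $P+O(N^{-1/2})$, and it remains to take $N$ large.
\end{proof}

\section{Theta numbers of random complexes}\label{sec:random}

We can now state and prove our main result.

\begin{theorem}\label{th:main}
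Let $k\geq1$, $c>0$ and $\eps>0$. There is $c_0>0$ such that, for $n\geq2$ and $c_0\log(n)/n\leq p\leq1-c_0\log(n)/n$, the inequalities
\[
(\nu_k(p)-\eps)\sqrt{nq/p}\leq\vartheta_k(X^k(n,p))\leq(\nu_k(p)+\eps)\sqrt{nq/p}
\]
hold with probability at least $1-n^{-c}$.
\end{theorem}

We continue to work along a sequence \eqref{eq:sequence}, and write $X=X^k(n,p)$.

\subsection{The linear constraints}

For a symmetric field or array $\rho$, let $\Sigma\rho$ be the sum of its images under the $m$ choices of $K$ among the roots. It is totally symmetric. The next proposition gives arrays which satisfy the primal and the dual linear constraints exactly, and whose links are close to a prescribed function of $\Xi$.

\begin{proposition}\label{prop:arrays}
Let $\delta\in\{\gamma_*,1/\gamma_*\}$, let $h$ be a $\delta$-stable polynomial with $h_0=0$, and put $\lambda=(h_1^2-\delta\sum_{j\geq2}h_j^2)^{1/2}$. For every $\eps>0$, there are a symmetric prime field $\sigma$ of norm $1$ and a symmetric array $u$, polynomial of bounded degree in the $\eta_H$, such that $M^i_u\in\cA$ and
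\[
\|P_iM_u^iP_i-h(\Xi_i)\|\leq\eps\qquad\text{for all }i.
\]
Moreover, we can require one of the following.
\begin{enumerate}
\item If $\delta=\gamma_*$: the array $u$ is totally symmetric, and $u=-\lambda\sqrt{q/(np)}$ on $X_k$.
\item If $\delta=1/\gamma_*$: we have $\Sigma u=-m\lambda\sqrt{p/(nq)}$ outside $X_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The array $e$ equals $\sqrt{q/(np)}$ on $X_k$ and $-\sqrt{p/(nq)}$ elsewhere. Put $\lambda'=-\lambda$ in case (1) and $\lambda'=\lambda$ in case (2). If $h$ is linear, we take $u=\lambda'e$ and $\sigma=\pm e$. So we may assume that $\delta<\infty$.

For a symmetric composite field $\rho$, define in the two cases
\[
u=\lambda'e+\frac{q-\eta}{q}\,\Sigma\rho^\circ,\qquad\qquad u=\lambda'e+\frac{m\rho^\circ-(q-\eta)\Sigma\rho^\circ}{m-q}.
\]
Since $q-\eta$ is the indicator function of the non-faces, (1) and (2) hold respectively. By Proposition \ref{prop:normal}(3), we have $M_u^i=M^i_{\rho^\circ}+M^i_{\lambda'e+T\rho}$, where respectively
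\[
T\rho=(\Sigma\rho-\rho)-\frac{\eta\Sigma\rho}{q_*},\qquad\qquad T\rho=\frac{\eta\Sigma\rho-q_*(\Sigma\rho-\rho)}{m-q_*}.
\]
By (F2), $T\rho$ is symmetric, prime and orthogonal to $e$. Also $\la T\rho,T\rho'\ra=\delta\la\rho,\rho'\ra$, because
\[
m-1+\frac{mp_*}{q_*}=\gamma_*,\qquad\qquad\frac{mp_*q_*+(m-1)q_*^2}{(m-q_*)^2}=\frac1{\gamma_*}.
\]

Let $\rho(\sigma)=\sum_{j\geq2}h_j\sigma^{\otimes j}$. Define symmetric prime fields by
\[
\sigma_0=0,\qquad h_1\sigma_{t+1}=\lambda'e+T\rho(\sigma_t).
\]
By (F1), we have $\la\sigma_{s+1},\sigma_{t+1}\ra=\Phi(\la\sigma_s,\sigma_t\ra)$, where
\[
\Phi(x)=h_1^{-2}\Big(\lambda^2+\delta\sum_{j\geq2}h_j^2x^j\Big).
\]
We have $\Phi(1)=1$, and stability says that $\Phi'(1)<1$. So $\Phi$ is a contraction of $[0,1]$. Since $\la\sigma_s,\sigma_t\ra$ is the $\min(s,t)$-th iterate of $\Phi$ at $0$, it follows that $\|\sigma_t\|\to1$ and $\|\sigma_{t+1}-\sigma_t\|\to0$.

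For large $t$, the fields $\sigma=\sigma_t/\|\sigma_t\|$ and $\rho=\rho(\sigma)$ therefore satisfy $\|\lambda'e+T\rho-h_1\sigma\|\leq\eps/2$. The conclusion follows from \eqref{eq:wick}.
\end{proof}

\subsection{The two bounds}

\begin{proposition}\label{prop:lower}
Let $(g,f)$ be admissible, with $g$ $\gamma_*$-stable. For every $\eps'>0$, with high probability,
\[
\vartheta_k(X)\geq\big(\Gamma_{\gamma_*}(g)^{1/2}-\eps'\big)\sqrt{nq/p}.
\]
\end{proposition}

\begin{proof}
Normalize $g_0=1$, and let $\eps>0$. Choose a $\gamma_*$-stable polynomial $h$ with $h_0=0$ such that $|h-(g-1)|\leq\eps$ on $[-2,2]$ and $|\lambda^2-\Gamma_{\gamma_*}(g)|\leq\eps$. Let $y$ be the array of Proposition \ref{prop:arrays}(1). By Proposition \ref{prop:positive}, or by $g\geq0$ if $k=1$, we have
\[
Q^*\Big(\sum_iM_y^i+k(1+2\eps)I\Big)Q\geq0.
\]
By Lemma \ref{lem:transfer}, with high probability the quadratic form of $A_y$ is at least $-k(1+3\eps)$ on unit vectors of $\ker\Ld$, and $\|A_y\|\leq C$ for some $C$ independent of $n$.

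Put $\bar y=\lambda\sqrt{q/(np)}$, so that $\bar y\to0$ and $n\bar y\to\infty$, and let
\[
Y=k(1+4\eps)I+A_y+\bar y\Ld.
\]
The off-diagonal weights $y+\bar y$ vanish on $X_k$. Since $\Ld$ equals $n$ on $(\ker\Ld)^\perp$, the Schur complement lemma gives $Y\succeq0$ for large $n$. Moreover,
\[
\trace Y=k\binom nk(1+4\eps+\bar y),\qquad\la\Ld,Y\ra\geq k\binom nk(n\bar y-C).
\]
Hence $\vartheta_k(X)\geq(\lambda\sqrt{nq/p}-C)/(1+4\eps+\bar y)$, and we take $\eps$ small.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $(g,f)$ be admissible, with $f$ $1/\gamma_*$-stable. For every $\eps'>0$, with high probability,
\[
\vartheta_k(X)\leq\big(\Gamma_{1/\gamma_*}(f)^{-1/2}+\eps'\big)\sqrt{nq/p}.
\]
\end{proposition}

\begin{proof}
Normalize $f_0=1$, and let $\eps>0$. Choose a $1/\gamma_*$-stable polynomial $h$ with $h_0=0$ such that $|h-(f-1)|\leq\eps$ on $[-2,2]$ and $|\lambda^2-\Gamma_{1/\gamma_*}(f)|\leq\eps$. Let $z$ and $\sigma$ be the array and the field of Proposition \ref{prop:arrays}(2). Then $\|P(I+M_z)P-f(\Xi)\|\leq2\eps$.

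We claim that, with high probability, there is $Z\succeq0$, indexed by $\binom{[n]}k$, such that the matrices $B_K=Z_K-I-z_K$ satisfy
\begin{equation}\label{eq:error}
\|PB_KP\|\leq4\eps,\qquad\|B_K\|\leq C\qquad\text{for all }K.
\end{equation}
Here $C$ is independent of $n$, and $\Pi=J/(n-k+1)$ and $P=I-\Pi$ act within the link. For $k=1$, take $Z=P(I+M_z)P+3\eps I$ and apply Lemma \ref{lem:transfer}.

For $k\geq2$, we have $f=\kappa w^2$. View the arrays of Proposition \ref{prop:gram} as $\binom nk\times n$ matrices $\Phi_l=(\phi_l(F,x))$, with entry $0$ if $x\in F$, and put
\[
Z=\frac\kappa N\sum_{l=1}^N\Phi_l\Big(I-\frac Jn\Big)\Phi_l^T\succeq0.
\]
The direct sum of the $Z_K$ is $\frac\kappa N\sum_lM_{\phi_l}\big(I-\frac{n-k+1}n\Pi\big)M_{\phi_l}^*$. In $\cA$, its compression by $P$ is within $\eps$ of $f(\Xi)$. So \eqref{eq:error} follows from Lemma \ref{lem:transfer}.

Let $Y$ be an optimal solution, with weights $y$, and write $\vartheta=\vartheta_k(X)$. From $B_K=PB_KP+\Pi B_K+PB_K\Pi$ and $Y_K\succeq0$ we get
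\[
|\la B_K,Y_K\ra|\leq4\eps\trace Y_K+2C\big(\trace Y_K\cdot\la\Pi,Y_K\ra\big)^{1/2}.
\]
By \eqref{eq:local1} and Cauchy--Schwarz, the sum over $K$ is at most $4k\eps+C'\sqrt{\vartheta/n}$, with $C'$ independent of $n$. The same decomposition, applied to the diagonal entries, gives $|Z_{F,F}-1|\leq4\eps+o(1)$ uniformly in $F$.

Since $y$ vanishes on $X_k$, Proposition \ref{prop:arrays}(2) and \eqref{eq:local1} give
\[
\sum_K\la z_K,Y_K\ra=2\sum_Hy(H)\,(\Sigma z)(H)=-\lambda\sqrt{p/(nq)}\,(\vartheta-k).
\]
Inserting these estimates into \eqref{eq:local2}, and using $\la Z,Y\ra\geq0$, we obtain
\[
\lambda\sqrt{p/(nq)}\,(\vartheta-k)\leq1+8k\eps+C'\sqrt{\vartheta/n}+o(1).
\]
Recall that $\vartheta\leq n$ and $1\ll\sqrt{nq/p}\ll n$. The inequality first shows that $\vartheta=O(\sqrt{nq/p})=o(n)$. It then gives $\vartheta\leq\lambda^{-1}(1+8k\eps+o(1))\sqrt{nq/p}$, and we take $\eps$ small.
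\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that no $c_0$ works. Then there is a sequence of pairs $(n,p)$ with $n\min(p,q)/\log n\to\infty$ along which the inequalities fail with probability greater than $n^{-c}$. After passing to a subsequence, \eqref{eq:sequence} holds. Apply Proposition \ref{prop:constant} at $p_*$, and then Propositions \ref{prop:lower} and \ref{prop:upper}. With high probability, $\vartheta_k(X)/\sqrt{nq/p}$ is within $\eps/2$ of $\nu_k(p_*)$. Since $\nu_k$ is continuous, this is a contradiction.
\end{proof}

\begin{corollary}
For every fixed $0<p<1$, formula \eqref{eq:graphs} holds with high probability.
\end{corollary}

\begin{proof}
For $k=1$, we have $\gamma=p/q$. In \eqref{eq:value}, $f=(s-x)_+$ and $g=(x-s)_+$, with $g_1=p$.
\end{proof}

\begin{remark}
We expect that $\vartheta_k(X^k(n,p))/\sqrt{nq/p}-\nu_k(p)$ tends to $0$ in probability as soon as $npq\to\infty$, but we have not proved this. The condition $npq\gg\log n$ is used in the choice of $D$: Lemma \ref{lem:transfer} requires $D\gg\log n$, while the kept edges in Proposition \ref{prop:normal} require $D\ll npq$.
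\end{remark}

\end{document}
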